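# Nekrasov functions solve the $q$-difference Toda chain in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bershtein, Gavrylenko and Marshakov conjectured that Fourier series of $K$-theoretic $SU(N)$ Nekrasov functions with a Chern–Simons term solve the non-autonomous $q$-difference Toda equations. We prove this for all $N$, including convergence. We also prove a quantum version in all ranks, with independent parameters $q_1,q_2$ and with fundamental matter. The proof carries the vanishing-theorem method of Nakajima and Yoshioka from a $(-1)$-curve to a $(-2)$-curve.

## 1. The problem and the results

### 1.1. Nekrasov functions

Multiplicative variables come with chosen logarithms. For $n\in\mathbb Z^N$ write $|n|=\sum n_\alpha$ and $uq^n=(u_\alpha q^{n_\alpha})_\alpha$.

Fix integers $N\ge1$, $f\ge0$ and $k$, and masses $\nu_1,\dots,\nu_f\in\mathbb C$. Put $P(x)=x^k\prod_i(1-\nu_ix)$. For a finite sum of monomials $A=\sum x_i$, let $\operatorname{rk}A$ be the number of terms, and put
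$$\bar A=\sum x_i^{-1},\qquad \det A=\prod x_i,\qquad P[A]=\prod P(x_i),\qquad \mathsf S[A]=\prod(1-x_i)^{-1}.$$

For a Young diagram $Y\subset\mathbb Z_{\ge0}^2$ let $K_Y(q_1,q_2)=\sum_{(i,i')\in Y}q_1^iq_2^{i'}$. For an $N$-tuple $\vec Y$ put $W=\sum u_\alpha$, $V=\sum u_\alpha K_{Y_\alpha}$, and
$$T^*=W\bar V+q_1q_2V\bar W-(1-q_1)(1-q_2)V\bar V.\tag{1}$$
By [NY1, Theorem 2.11], $T^*$ is a sum of $2N|\vec Y|$ monomials $q_1^iq_2^{i'}u_\alpha/u_\beta$, with $i\ne i'$ when $\alpha=\beta$. The instanton series, which is symmetric in $q_1,q_2$, is
$$Z(u;q_1,q_2|z)=\sum_{\vec Y}z^{|\vec Y|}P[V]\,\mathsf S[T^*].$$

For $|q_1|<1<|q_2|$ put $\gamma(x)=\prod_{i,i'\ge0}(1-xq_1^iq_2^{-i'-1})^{-1}$ and $a_\alpha=\log u_\alpha-\frac12\log(q_1q_2)$. The full Nekrasov function is
$$\mathcal Z=\exp\Big(-\sum_\alpha\Big[\frac{3a_\alpha^2\log z+ka_\alpha^3}{6\log q_1\log q_2}+\frac{ka_\alpha}{12}\Big]\Big)\,
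\frac{\prod_{\alpha\ne\beta}\gamma(q_1q_2u_\alpha/u_\beta)}{\prod_{i,\alpha}\gamma(\nu_iu_\alpha)}\;Z.\tag{2}$$

### 1.2. The conjecture and previous results

Let $f=0$, $\sum\log u_\alpha=0$ and $\prod s_\alpha=1$. Define
$$\tau_j(z)=\sum_{\Lambda\in\mathbb Z^N,\ |\Lambda|=j}s^\Lambda\,\mathcal Z(uq^{\Lambda-j/N};q,q^{-1}|z),\qquad j\in\mathbb Z/N.$$
Bershtein, Gavrylenko and Marshakov [BGM2] conjectured that, for $0\le k\le N$,
$$\tau_j(qz)\,\tau_j(q^{-1}z)=\tau_j(z)^2-z^{1/N}\tau_{j+1}(q^{k/N}z)\,\tau_{j-1}(q^{-k/N}z).\tag{3}$$
The sign of the last term is a convention: it changes under $\log z\mapsto\log z+\pi iN$.

Equation (3) is the deautonomized cluster Toda chain of type $Y^{N,k}$. The conjecture is a higher-rank $q$-analogue of the Gamayun–Iorgov–Lisovyy formula for Painlevé tau functions. The best previous results that I know concern $N=2$.

- The case $N=2$, $k=0$ was conjectured in [BS1]. Bershtein and Shchechkin [BS2] proved the rank two equations from the Nakajima–Yoshioka blowup equations.
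- Matsuhira and Nagoya [MN] obtained rank two solutions by degenerating the Jimbo–Nagoya–Sakai solution of $q$-Painlevé VI.
- A quantum version for $N=2$, with $q_1q_2\neq1$, was conjectured in [BGM1]. Shchechkin [Sh] derived rank two bilinear relations of this kind, again from the blowup equations.

I know of no earlier proof of (3), or of its quantization, for any $N\ge3$. This account of the literature is from memory.

### 1.3. New results

**Theorem A.** *Let $N\geq1$, $|k|\le N$, $0<|q|<1$, and $u_\alpha/u_\beta\notin q^{\mathbb Z}$ for $\alpha\ne\beta$. For small $|z|>0$, the series $\tau_j$ converge absolutely and satisfy (3).*

For the quantum version, allow any $f$ and drop the constraint on $u$. Fix $h$ with $|h|\ge1$, and let $0<|q|<1$. Introduce mutually commuting symbols $s_0,s_1,\dots,s_N,\sigma$ with
$$s^\Lambda s_0^m\sigma\cdot\varphi(u,z,q)=\varphi(uh^\Lambda,zh^m,q/h)\cdot s^\Lambda s_0^m\sigma .$$
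Following the rank two construction of [BGM1], put
$$\mathcal T_{j,m}=\sum_{|\Lambda|=j}\mathcal Z(uq^\Lambda;q,h/q\,|\,q^mz)\;s^\Lambda s_0^m\sigma\qquad(j,m\in\mathbb Z).$$
In a product of two such series, each coefficient is a prefactor times a well-defined formal power series in $z$ (Lemma 1). The following identities hold in that sense.

**Theorem B.**

1. *If $-N<k\le k+f\le N$, then*
$$\mathcal T_{j,m+1}\mathcal T_{j,m-1}=\mathcal T_{j,m}^2-\mathcal T_{j+1,m}\mathcal T_{j-1,m}.\tag{4}$$
2. *Let $-N\le k\le k+f\le N$, and put $l=j-j'$, $g=m-m'$. If $|g|\le l+1$ and $|g+k|,|g+k+f|\le N-l+1$, then*
$$\mathcal T_{j,m}\mathcal T_{j',m'}=h^{lg/2}\,\mathcal T_{j',m'}\mathcal T_{j,m}.\tag{5}$$
3. *If $\log h=0$, then (4) holds for all $k$ and $f$.*

These are the exchange and commutation relations of a quantum $Q$-system, of the kind studied by Di Francesco and Kedem. For example, let $f=0$ and choose integers with $|m_{j+1}-m_j|\le1$ and $m_{j+N}=m_j-k$. By (5), the $2N$ elements $\mathcal T_{j,m_j},\mathcal T_{j,m_j+1}$, $0\le j<N$, commute pairwise up to powers of $h$, as a quantum cluster requires.

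### 1.4. Method

Nakajima and Yoshioka [NY2] compute the Euler characteristic of a determinant line bundle, on the moduli space of sheaves on the blowup of $\mathbb C^2$, in two ways. Localization gives an expression bilinear in $Z$. Kawamata–Viehweg vanishing and normality identify the direct image under a contraction as either the structure sheaf or zero.

We do the same for the resolution of $\mathbb C^2/\pm1$. Here the direct image is *the ideal sheaf of a smaller variety of the same kind*, and this produces the third term of (4). A second vanishing theorem moves the identity between stability chambers and also gives (5).

The link between Painlevé equations and $\mathbb C^2/\pm1$ is due to Bershtein and Shchechkin. Bilinear localization formulas on the resolution appear in work of Bonelli, Maruyoshi and Tanzini. The chambers were compared in cohomology by Ito–Maruyoshi–Okuda and by Ohkawa. We prove the versions we need.

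## 2. Reduction to bilinear sums

Put $t_1=q^{1/2}$ and $t_2=h/t_1$. Consider the coefficient of $s^Ms_0^{m+m'}\sigma^2$ in $\mathcal T_{j,m}\mathcal T_{j',m'}$. It is a sum over $\Lambda+\Lambda'=M$.

Put $n=\Lambda-\Lambda'$ and $e=ut_1^M$, and rename $zt_1^{m+m'}$ as $z$. Let $c\in\{0,1\}^N$ be the reduction of $M$ modulo 2. With $l=j-j'$ and $g=m-m'$, the coefficient is
$$\mathcal B_{l,g}=\sum_{n\equiv c\ (2),\ |n|=l}\mathcal Z(et_1^n;t_1^2,t_2/t_1|t_1^gz)\;\mathcal Z(et_2^n;t_1/t_2,t_2^2|t_2^gz).$$
So (4) and (5) follow, respectively, from the identities
$$\mathcal B_{0,2}=\mathcal B_{0,0}-\mathcal B_{2,0},\qquad \mathcal B_{l,g}=h^{lg/2}\mathcal B_{-l,-g}\tag{6}$$
for all $c$. From now on $c$ is fixed, $\hbar=\log h$, and $a_\alpha=\log e_\alpha-\hbar/2$.

For $p=1,2$ and $r\in\mathbb Z$, with parity $\epsilon(r)\in\{0,1\}$, define
$$D_p=(1-t_p^2)(1-h/t_p^2),\quad \chi_r=\sum_p\frac{t_p^r}{D_p},\quad \Gamma_r=\chi_{\epsilon(r)}-\chi_r,\quad H_r=\frac{t_1^{r+1}-t_2^{r+1}}{t_1-t_2}.$$
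Then $\Gamma_0=\Gamma_1=0$ and $\Gamma_{r+2}-\Gamma_r=H_r$. Induction in both directions shows that $\Gamma_r$ is a finite sum of monomials and that
$$\operatorname{rk}\Gamma_r=\lfloor r^2/4\rfloor,\qquad \log\det(e_\alpha\Gamma_r)=\lfloor r^2/4\rfloor a_\alpha+\frac{r^3-r}{12}\hbar.\tag{7}$$
For $n\in\mathbb Z^N$ put
$$A_n=\sum_\alpha e_\alpha\Gamma_{n_\alpha},\qquad \Theta_n=h\sum_{\alpha\ne\beta}\frac{e_\alpha}{e_\beta}\Gamma_{n_\alpha-n_\beta},\qquad \Delta_n=\exp\sum_\alpha\Big(\frac{n_\alpha a_\alpha}2+\frac{n_\alpha^2\hbar}4\Big).$$

**Lemma 1.** *There is a nonzero prefactor $\Pi$, independent of $l$ and $g$, such that*
$$\mathcal B_{l,g}=\Pi\sum_{n\equiv c,\ |n|=l}z^{\operatorname{rk}A_n}\Delta_n^g\,P[A_n]\,\mathsf S[\Theta_n]\prod_{p=1}^2Z(et_p^n;t_p^2,h/t_p^2\,|\,t_p^gz).$$

*Proof.* Let $\theta_p=\log t_p$. For a cubic $\varphi(\theta)=\sum\varphi_i\theta^i$,
$$-\frac{\varphi(\theta_1)}{2\theta_1(\theta_2-\theta_1)}-\frac{\varphi(\theta_2)}{2\theta_2(\theta_1-\theta_2)}=-\frac{\varphi_0}{2\theta_1\theta_2}+\frac{\varphi_2+\hbar\varphi_3}2.$$
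Apply this to $\varphi=\frac12(\log z+g\theta)(a_\alpha+n_\alpha\theta)^2+\frac k6(a_\alpha+n_\alpha\theta)^3$, and include the linear term of (2). Up to a term independent of $n$ and $g$, the two exponents add up to
$$g\log\Delta_n+\sum_\alpha\Big[\frac{n_\alpha^2}4(\log z+ka_\alpha)+k\hbar\,\frac{n_\alpha^3-n_\alpha}{12}\Big].$$
By (7), this gives $z^{\operatorname{rk}A_n}\Delta_n^g(\det A_n)^k$, up to a factor independent of $n\equiv c$ and $g$.

For small $x$ we have $\log\gamma(x)=-\sum_{i\ge1}x^i/\big(i(1-q_1^i)(1-q_2^i)\big)$. Write $\gamma_1,\gamma_2$ for the functions $\gamma$ in the two factors. Comparing logarithms and continuing meromorphically gives
$$\prod_p\gamma_p(xt_p^r)=\mathsf S[x\Gamma_r]\prod_p\gamma_p(xt_p^{\epsilon(r)}).$$
Taking $x=he_\alpha/e_\beta$ gives $\mathsf S[\Theta_n]$. Taking $x=\nu_ie_\alpha$ gives the remaining factors of $P[A_n]$. ∎

Only finitely many $n$ contribute to each power of $z$, and no denominator vanishes identically when $h$ is fixed. So we may prove identities among the series $\mathcal B_{l,g}/\Pi$ with $t_1,t_2,e_\alpha$ independent and $h=t_1t_2$.

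## 3. The moduli spaces

Regard $t_1,t_2,e_\alpha$ as the basic characters of a torus $\mathbb T$. Declare $t_1,t_2$ odd and give $e_\alpha$ parity $c_\alpha$. A rational function $A$ then has even and odd parts $A_0,A_1$.

Let $W=\bigoplus e_\alpha=W_0\oplus W_1$, with $w_i=\dim W_i$. Let $V=V_0\oplus V_1$ be a graded vector space of dimension $v=(v_0,v_1)$. Put $G=GL(V_0)\times GL(V_1)$ and $\mathfrak g=\operatorname{Lie}G$. Let $\mathbf M$ be the $\mathbb T\times G$-module of parity-preserving maps
$$B_p:t_pV\to V\ \ (p=1,2),\qquad I:W\to V,\qquad J:hV\to W.$$
The moment map is $\mu=[B_1,B_2]+IJ=(\mu_0,\mu_1)\in h^{-1}\mathfrak g$.

With $F_i=t_1V_{1-i}\oplus t_2V_{1-i}\oplus W_i$, we have maps
$$hV_i\xrightarrow{\ \mathsf b_i=(B_2,-B_1,J)\ }F_i\xrightarrow{\ \mathsf a_i=(B_1,B_2,I)\ }V_i,\qquad \mu_i=\mathsf a_i\mathsf b_i.$$
Put
$$D=(1-t_1)(1-t_2),\qquad \mathcal E=W-DV.$$
Then $\mathcal E_i=F_i-(1+h)V_i$. The virtual rank of $\mathcal E_1$ is $l(v)=w_1+2v_0-2v_1$.

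For $\xi\in\mathbb R$ let $\zeta=(\zeta_0,\zeta_1)=(\xi,1-\xi)$. A point of $\mathbf M$ is *$\xi$-semistable* if every graded $B$-invariant subspace $S\subset V$ satisfies
$$S\subset\ker J\Rightarrow\zeta\cdot\dim S\ge0,\qquad S\supset\operatorname{im}I\Rightarrow\zeta\cdot\dim(V/S)\le0.$$
Write $\mathbf M^\xi$ for the semistable locus. For rational $\xi$, this is GIT semistability for a rational character of $G$ [Ki].

A *wall* is a value of $\xi$ with $\zeta\cdot b=0$ for some dimension vector $0\ne b=(b_0,b_1)\le v$. Thus $\xi=b_1/(b_1-b_0)$. There are no walls in $(0,1)$, and on a wall
$$\xi\ge1\Rightarrow b_1>b_0,\qquad \xi\le0\Rightarrow b_0>b_1.\tag{8}$$

We use three standard results.

**(F1) Smoothness and localization** ([N1], [Th]; compare [NY2, §1.2]). Off the walls, $G$ acts freely on $\mathbf M^\xi$ and $\mu$ is a submersion there. The quotient $\mathcal M_\xi(v)=(\mu^{-1}(0)\cap\mathbf M^\xi)/G$ is smooth. It is projective over an affine variety which $\mathbb T$ contracts to a point. Hence the cohomology of an equivariant bundle $R$ has finite-dimensional weight spaces. If the fixed set is finite, the character-valued Euler characteristic is
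$$\chi(R)=\sum_{x\text{ fixed}}R_x\,\mathsf S[T_x^*],$$
where
$$T_x^*=(W\bar V+hV\bar W-DV\bar V)_0=h\Big(\frac{W\bar W-\mathcal E\bar{\mathcal E}}D\Big)_0.\tag{9}$$

**(F2) Reflections** ([N2], [Ma]). Let $\xi$ be irrational and $\zeta_i>0$, so that $\mathsf a_i$ is surjective. Replace $V_i$ by $V_i'=h^{-1}\ker\mathsf a_i$. Let $\mathsf b_i'$ be the inclusion, and define $\mathsf a_i'$ by $\mathsf b_i'\mathsf a_i'=\mathsf b_i\mathsf a_i$. This gives an isomorphism $\mathcal M_\xi(v)\cong\mathcal M_{\xi'}(v')$, where $\xi'=-\xi$ for $i=0$ and $\xi'=2-\xi$ for $i=1$. It is $\mathbb T$-equivariant by construction.

**(F3) Teleman's vanishing theorem** ([Te, §2], and the quantization theorem in [HL]). The unstable locus of $\mathbf M$ has a Kempf–Hesselink stratification. Each stratum $\Sigma$ comes with a nontrivial cocharacter $\lambda$ of $G$ that fixes some point of $\Sigma$. Its normal space there has class $\mathbf M^{<0}-\mathfrak g^{<0}$, where superscripts refer to $\lambda$-weights. Suppose $\Sigma$ is closed in an invariant open set $U$. If all $\lambda$-weights of a $G$-module $R$ are strictly smaller than
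$$\eta_\lambda=\operatorname{wt}\det\mathfrak g^{<0}-\operatorname{wt}\det\mathbf M^{<0},$$
then restriction $H^*(U,\mathcal O\otimes R)^G\to H^*(U\setminus\Sigma,\mathcal O\otimes R)^G$ is an isomorphism.

Write $\mathcal M_-(v)$, $\mathcal M_\circ(v)$, $\mathcal M_+(v)$ for the varieties with $\xi\ll0$, $0<\xi<1$, $\xi\gg0$, respectively. The outer two parametrize framed sheaves on the resolution of $\mathbb C^2/\pm1$ by a theorem of Nakajima, but we will not need this.

For $\mathcal M_\circ$, stability says that $\operatorname{im}I$ generates $V$. As on $\mathbb C^2$, the fixed points are $N$-tuples of Young diagrams, with $V=\sum e_\alpha K_{Y_\alpha}(t_1,t_2)$.

The $V_i$ define tautological bundles. Our analogue of the line bundle $\mu(C)$ of [NY2] is
$$\mathcal L=\det V_0\otimes(\det V_1)^{-1}\otimes\exp\Big(\tfrac12\sum c_\alpha a_\alpha\Big),$$
where the last factor is a character of a finite cover of $\mathbb T$. If $l(v)=0$, then $v_1-v_0=w_1/2$, and therefore
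$$\det\mathcal E_1=\mathcal L^2.\tag{10}$$

Interpret $P[V_0]$ as the class $(\det V_0)^k\bigotimes_{i=1}^f\sum_r(-\nu_i)^r\Lambda^rV_0$. For $\star\in\{-,\circ,+\}$ put
$$X^\star_{l,g}=\sum_{v:\ l(v)=l}z^{v_0}\,\chi\big(\mathcal M_\star(v),P[V_0]\otimes\mathcal L^g\big).$$

## 4. The three-term relation

Let $F$ be a vector space of dimension $2d$. For $0\le r\le d$, let $\mathcal X_r$ parametrize an $r$-dimensional quotient $\mathsf a:F\to Q$ together with a map $\mathsf b:Q\to\ker\mathsf a$. This is the cotangent bundle of a Grassmannian. Put $\mathcal X_{-1}=\emptyset$.

Let $\pi_r=\mathsf b\mathsf a:\mathcal X_r\to\operatorname{End}F$, and let $E\subset\mathcal X_d$ be the divisor $\det\mathsf b=0$.

**Lemma 2.** *There is a $GL(F)\times\mathbb C^*$-equivariant exact sequence*
$$0\to\pi_{d*}\mathcal O(-E)\to\pi_{d*}\mathcal O\to(\pi_{d-1})_*\mathcal O\to0.$$
*The higher direct images of all three sheaves vanish.*

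*Proof.* The case $d=0$ is trivial. The map $\pi_r$ is projective with image
$$\mathcal N_r=\{A:A^2=0,\ \operatorname{rank}A\le r\},$$
and it is an isomorphism over the matrices of rank $r$. The variety $\mathcal N_r$ is the closure of a conjugacy class, so it is normal [KP]. Hence $\pi_{r*}\mathcal O=\mathcal O_{\mathcal N_r}$.

The canonical bundle of $\mathcal X_r$ is trivial. Since $\pi_r$ is birational onto its image, relative Kawamata–Viehweg vanishing [KMM, Theorem 1-2-3] shows that every $\pi_r$-nef line bundle has no higher direct images. This applies to $\mathcal O$. It also applies to $\mathcal O(-E)$, which non-equivariantly is the globally generated bundle $(\det Q)^2$.

The divisor $E$ is reduced, because locally over the Grassmannian it is cut out by the determinant of a generic matrix. It maps onto $\mathcal N_{d-1}$. So $\pi_{d*}\mathcal O(-E)$ is the ideal of the reduced subvariety $\mathcal N_{d-1}\subset\mathcal N_d$. This gives the sequence. ∎

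**Proposition 3.** *For all $k$ and $f$, we have $X^\circ_{0,-2}=X^\circ_{0,0}-X^\circ_{2,0}$.*

*Proof.* Fix $v=(v_0,d)$ with $l(v)=0$. Then $F=F_1$ has dimension $2d$. We describe $\mathcal M_\circ(v_0,r)$ for $r=d$ and $r=d-1$ by first dividing by $GL(V_1)$.

Up to sign, the blocks of $A=\mathsf b_1\mathsf a_1$ are all compositions of two arrows passing through $V_1$. In particular, $\mu_0$ is a function of $(A,I|_{W_0},J|_{V_0})$. Stability is equivalent to two conditions:

- $\mathsf a_1$ is surjective;
- the operators $B_pB_{p'}$ generate $V_0$ from $I(W_0)+B_1I(W_1)+B_2I(W_1)$.

The second condition defines an open set, independent of $r$,
$$\Omega\subset\operatorname{Hom}(hF,F)\times\operatorname{Hom}(W_0,V_0)\times\operatorname{Hom}(hV_0,W_0).$$
The projection $\operatorname{pr}:\Omega\to\operatorname{End}F$ is flat. The quotient by $GL(V_1)$ of the stable part of $\mu_1^{-1}(0)$ is $\Omega\times_{\operatorname{End}F}\mathcal X_r$.

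By (F1), $\mu_0$ is a submersion on this quotient. So its Koszul complex $\operatorname{Kos}(\mu_0)$ resolves its zero locus. Let $R$ be a $GL(V_0)$-module and $\mathcal F$ an equivariant line bundle on $\mathcal X_r$. Flat base change and the projection formula give
$$H^*(\mathcal M_\circ(v_0,r),R\otimes\mathcal F)=\mathbb H^*\big(\Omega,\operatorname{Kos}(\mu_0)\otimes R\otimes\operatorname{pr}^*\mathbf R\pi_{r*}\mathcal F\big)^{GL(V_0)}.$$

The determinant of $\mathsf b_1:hV_1\to\ker\mathsf a_1$ is an invariant section of $\det\mathcal E_1$. By (10), $\mathcal O(-E)$ therefore induces $\mathcal L^{-2}$. Lemma 2 now gives a long exact sequence, and hence
$$\chi(\mathcal M_\circ(v_0,d),R\otimes\mathcal L^{-2})=\chi(\mathcal M_\circ(v_0,d),R)-\chi(\mathcal M_\circ(v_0,d-1),R).$$
Since $l(v_0,d-1)=2$, the proposition follows by linearity and summation over $v_0$. ∎

## 5. Changing the chamber

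**Proposition 4.** *Suppose $-N\le k\le k+f\le N$.*

*(a) If $|g|\le l+1$, then $X^+_{l,g}=X^\circ_{l,g}$.*

*(b) If $|g+k|,|g+k+f|\le N-l+1$, then $X^-_{l,g}=X^\circ_{l,g}$.*

*Proof.* Fix $v$ with $l(v)=l$. It suffices to treat each module
$$R=(\det V_0)^k\otimes\bigotimes_{i=1}^f\Lambda^{r_i}V_0\otimes\mathcal L^g.$$
Let $\xi_0$ be a wall, with $\xi_0\ge1$ in case (a) and $\xi_0\le0$ in case (b). Let $\xi$ be a nearby rational number on either side. We show that restriction
$$\mathbb H^*(\mathbf M^{\xi_0},\operatorname{Kos}(\mu)\otimes R)^G\to\mathbb H^*(\mathbf M^{\xi},\operatorname{Kos}(\mu)\otimes R)^G=H^*(\mathcal M_\xi(v),R)\tag{11}$$
is an isomorphism. It is $\mathbb T$-equivariant, so crossing the walls one at a time then proves the proposition.

*Reduction to an inequality.* Kempf's measure of instability takes finitely many values, is constant on strata, and is uniformly Lipschitz in the character. Hence, for $\xi$ close to $\xi_0$, the set $\mathbf M^{\xi_0}$ is a sublevel set of the measure for $\xi$. So $\mathbf M^\xi$ is obtained from it by successively removing closed strata. The cocharacter $\lambda$ of such a stratum fixes a point of $\mathbf M^{\xi_0}$.

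Write $\|\cdot\|$ for the sum of the absolute values of the $\lambda$-weights of a module. Both $\mathbf M$ and $\mathfrak g$ are self-dual $G$-modules, so $\eta_\lambda=\frac12\|\mathbf M\|-\frac12\|\mathfrak g\|$. The terms $\Lambda^i\mathfrak g^*$ of the Koszul complex have weights at most $\frac12\|\mathfrak g\|$. By (F3), it suffices to prove that
$$\text{every $\lambda$-weight of $R$ is smaller than }\tfrac12\|\mathbf M\|-\|\mathfrak g\|.\tag{12}$$

*Decomposition into layers.* For $\rho\in\mathbb Z+\frac12$, let $V(\rho)$ be the sum of the $\lambda$-weight spaces of $V$ whose weights are separated from $0$ by $\rho$. Let $b(\rho)$ be its dimension vector.

At a point fixed by $\lambda$, the space $V(\rho)$ is $B$-invariant and lies in $\ker J$. It also has a $B$-invariant complement containing $\operatorname{im}I$. Semistability at $\xi_0$ therefore forces $(\xi_0,1-\xi_0)\cdot b(\rho)=0$. So (8) applies to every nonzero $b(\rho)$. At least one $b(\rho)$ is nonzero, since $\lambda$ is nontrivial.

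The distance between two integers is the number of half-integers separating them. Therefore $\frac12\|\mathbf M\|-\|\mathfrak g\|=\sum_\rho\eta(b(\rho))$, where
$$\begin{aligned}\eta(b)&=\sum_{i=0,1}b_i\big(w_i+2(v_{1-i}-b_{1-i})-2(v_i-b_i)\big)\\&=(N-l)b_0+lb_1+2(b_0-b_1)^2.\end{aligned}$$

In every weight of $(\det V_0)^k\bigotimes\Lambda^{r_i}V_0$, each basis vector of $V_0$ occurs with exponent in $[k,k+f]$. So every $\lambda$-weight of $R$ is a sum over $\rho$ of terms
$$\pm\big(\kappa b_0+g(b_0-b_1)\big),\qquad b=b(\rho),$$
with real numbers $\kappa=\kappa(\rho)\in[k,k+f]$. We compare the two sums term by term, for $b\ne0$.

In case (a), $x=b_1-b_0\ge1$, and
$$|\kappa b_0-gx|\le Nb_0+(l+1)x<Nb_0+lx+2x^2=\eta(b).$$
In case (b), $x=b_0-b_1\ge1$, and
$$|\kappa b_1+(\kappa+g)x|\le Nb_1+(N-l+1)x<Nb_1+(N-l)x+2x^2=\eta(b).$$
This proves (12). ∎

## 6. Localization

Put $\psi_p^\pm(A)=A_0+t_p^{\pm1}A_1$.

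**Lemma 5.** *The fixed points of $\bigsqcup_{l(v)=l}\mathcal M_\pm(v)$ correspond bijectively to triples $(n,\vec Y^1,\vec Y^2)$ with $n\equiv c$ and $|n|=\pm l$. Each $\mathcal M_\pm(v)$ has finitely many. At such a point,*
$$\psi_p^\pm(\mathcal E)=W^{(p)}-D_pV^{(p)},\tag{13}$$
*where*
$$W^{(p)}=\sum_\alpha e_\alpha t_p^{n_\alpha},\qquad V^{(p)}=\sum_\alpha e_\alpha t_p^{n_\alpha}K_{Y_\alpha^p}(t_p^2,h/t_p^2).$$

*Proof.* We first treat $\mathcal M_+$.

*Step 1: reflections.* The reflection (F2) gives $V_i'=V_i+h^{-1}\mathcal E_i$. Hence
$$\mathcal E_i'=-h^{-1}\mathcal E_i,\qquad \mathcal E_{1-i}'=\mathcal E_{1-i}+(t_1^{-1}+t_2^{-1})\mathcal E_i,$$
and so $\mathcal E'_{1-i}+t_p\mathcal E_i'=t_p^{-1}(\mathcal E_i+t_p\mathcal E_{1-i})$.

For $\xi>0$, let $\Phi$ be the reflection at $0$ followed by the reflection at $1$. It replaces $\xi$ by $\xi+2$ and multiplies $\psi_p^+(\mathcal E)$ by $t_p^{-2}$.

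These formulas act separately on the $e_\alpha$-components of the characters. For one component, let $r$ be the virtual rank of $\mathcal E_1$. Then $\Phi$ replaces $r$ by $r-2$ and adds $1-r$ to $\dim V_0$. So it preserves
$$\omega=\dim V_0-\lfloor r^2/4\rfloor.$$

*Step 2: cores.* In $\mathcal M_\circ$, the $e_\alpha$-component of a fixed point is a Young diagram. Removing dominoes leaves a unique staircase $\delta_d=\{i+i'<d\}$, its 2-core. The diagrams with a given core and a given number of dominoes are equinumerous with pairs of partitions of that total size [Mac, I.1, Example 8].

We have $1-DK_{\delta_d}=H_d-hH_{d-1}$. So $\delta_d$ has $r=d+1$ if $d+c_\alpha$ is odd, and $r=-d$ otherwise. In both cases it has $\lfloor r^2/4\rfloor$ even boxes. A domino adds one box of each parity. Thus $r\in c_\alpha+2\mathbb Z$ labels the cores bijectively, and $\omega$ is the number of dominoes.

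Fix $v$ and take $L$ large. Via $\Phi^L$, the fixed points of $\mathcal M_+(v)$ correspond to tuples of diagrams with labels $r_\alpha=n_\alpha+2L$ and domino numbers $\omega_\alpha\geq 0$, subject to
$$n\equiv c,\qquad |n|=l(v),\qquad \sum_\alpha(\lfloor n_\alpha^2/4\rfloor+\omega_\alpha)=v_0.$$
These conditions bound $n$ and $\omega$ independently of $L$. So for large $L$, the $\alpha$-th core is $\delta_d$ with $d=n_\alpha+2L-1\ge\omega_\alpha$.

*Step 3: diagrams with a large core.* Take $Y^1,Y^2$ of total size $\omega_\alpha$. Lengthen the rows of $\delta_d$ by twice the rows of $Y^1$, and its columns by twice the rows of $Y^2$. The two additions are disjoint because $\omega_\alpha\le d$. The result is a Young diagram with character
$$K_{\delta_d}+\sum_pt_p^d(1+t_p)K_p,\qquad K_p=K_{Y^p}(t_p^2,h/t_p^2).$$
It has label $d+1$ and domino number $\omega_\alpha$. Its contribution to $\mathcal E$ is
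$$e_\alpha\big[H_d-hH_{d-1}-t_1^d(1-t_1^2)(1-t_2)K_1-t_2^d(1-t_2^2)(1-t_1)K_2\big].$$
Since $e_\alpha t_p^d$ is odd and $K_p$ is even, $\psi_p^+$ sends this to $e_\alpha t_p^{d+1}(1-D_pK_p)$.

In particular these diagrams are distinct. By the count in Step 2, there are no others. Multiplying by $t_p^{-2L}$ gives (13).

*Step 4: the other chamber.* Exchanging the two parities replaces $(c,\xi,l)$ by $(1-c,1-\xi,N-l)$. So on $\mathcal M_-$, the class $\mathcal E_1+t_p\mathcal E_0$ has the form (13), with a vector $n'\equiv1-c$ satisfying $|n'|=N-l$. Divide by $t_p$ and put $n_\alpha=n_\alpha'-1$. ∎

**Proposition 6.** *For all $k$ and $f$, we have $X^\pm_{l,g}=h^{\mp lg/4}\,\Pi^{-1}\mathcal B_{\pm l,\pm g}$.*

*Proof.* Direct calculation gives
$$(1/D)_0=\frac{1+h}{(1-t_1^2)(1-t_2^2)}=\chi_0,\qquad (1/D)_1=\frac{t_1+t_2}{(1-t_1^2)(1-t_2^2)}=\chi_1=\chi_{-1}.$$
Consequently, for Laurent polynomials $A,A'$,
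$$\Big(\frac{A\bar A'}D\Big)_0=\sum_p\frac{\psi_p^\pm(A)\overline{\psi_p^\pm(A')}}{D_p},\qquad \Big(\frac AD\Big)_1=\sum_p\frac{t_p^{\mp1}\psi_p^\pm(A)}{D_p}.$$
Apply these formulas to $V=(W-\mathcal E)/D$ and to (9), using (13). With $\mathbf 1=(1,\dots,1)$, we obtain
$$V_0=A_n+\sum_pV^{(p)},\qquad V_1=A_{n\mp\mathbf 1}+\sum_pt_p^{\mp1}V^{(p)},\qquad T_x^*=\Theta_n+\sum_pT^*_{(p)}.$$
Here $T^*_{(p)}$ is (1) for $\vec Y^p$ with parameters $(et_p^n;t_p^2,h/t_p^2)$.

By (7),
$$\log\frac{\det A_n}{\det A_{n\mp\mathbf 1}}=\pm\log\Delta_n-\frac12\sum c_\alpha a_\alpha-\frac{|n|\hbar}4.$$
Since $|n|=\pm l$, the fibre of $\mathcal L$ is $h^{\mp l/4}\Delta_n^{\pm1}\prod_pt_p^{\pm|\vec Y^p|}$.

Substitute these characters into (F1) and sum over $\vec Y^1,\vec Y^2$. The result is $h^{\mp lg/4}$ times the sum in Lemma 1 for $(\pm l,\pm g)$. ∎

## 7. Proof of Theorem B

**Part 1.** Proposition 4(a) applies to $(l,g)=(0,0)$ and $(2,0)$. Since $k\ge1-N$, Proposition 4(b) applies to $(0,-2)$. So Proposition 3 becomes
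$$X^-_{0,-2}=X^+_{0,0}-X^+_{2,0}.$$
By Proposition 6, this is the first identity in (6).

**Part 2.** Both parts of Proposition 4 apply, so $X^+_{l,g}=X^-_{l,g}$. By Proposition 6, this is the second identity in (6).

**Part 3.** It suffices to show that $X^\circ_{l,g}=X^\pm_{l,g}$ for all $k,f,l,g$ when $t_1=t$ and $t_2=t^{-1}$. No tangent weight becomes trivial under this specialization.

The usual bijection between pairs $(n,Y)$ and sets $\mathfrak m\subset\mathbb Z$ differing finitely from $\mathbb Z_{\ge0}$ is given by
$$t^n\big(1-(1-t)(1-t^{-1})K_Y(t,t^{-1})\big)=(1-t)\sum_{i\in\mathfrak m}t^i.$$
At a fixed point of $\mathcal M_\circ$, the coefficient of $e_\alpha$ in $\mathcal E$ has this form, with charge $n=0$. The coefficients of $e_\alpha$ in $\psi_1^+(\mathcal E)$ and $\psi_2^+(\mathcal E)$ are then
$$(1-t^2)\sum_{i\in\mathfrak m,\ i\equiv c_\alpha}t^i\qquad\text{and}\qquad(1-t^2)\sum_{i\in\mathfrak m,\ i\not\equiv c_\alpha}t^{i-1}.$$
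By the same bijection in the variable $t^2$, these are uniquely of the form
$$t^{n'}\big(1-D_1K_{Y^1}(t^2,t^{-2})\big)\qquad\text{and}\qquad t^{n''}\big(1-D_2K_{Y^2}(t^{-2},t^2)\big),$$
with $n'\equiv n''\equiv c_\alpha$. Charge zero is exactly the condition $n'+n''=0$.

Comparing with (13), we get a bijection between the fixed points of $\mathcal M_\circ$ and $\mathcal M_+$ that preserves the specialized $\mathcal E$. It therefore preserves $V_0$, $V_1$, $T_x^*$ and every localization term. Exchanging parities gives the same conclusion for $\mathcal M_-$. ∎

## 8. Proof of Theorem A

Take $f=0$ and $\log h=0$. The symbols $s_\alpha$ are now central. Give them numerical values with $\prod s_\alpha=1$, and put $s_0=\sigma=1$.

**Convergence.** Fix $j$ and consider the terms of $\mathcal T_{j,0}$. Constants $C$ are independent of $\Lambda$, $\vec Y$ and $z$. In this section, $\|\cdot\|$ is the additive function that sends $q^r$ times a monomial in $u$ to $|r|$.

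Our hypothesis on $u$ gives
$$|1-q^ru_\alpha/u_\beta|\ge C^{-1}|q|^{\min(r,0)}\tag{14}$$
unless $\alpha=\beta$ and $r=0$. At the parameters $uq^\Lambda$, formula (1) reads
$$T^*=W\bar V+V\bar W+(q+q^{-1}-2)V\bar V.$$
This is self-dual, so (14) gives $|\mathsf S[T^*]|\le C^{|\vec Y|}|q|^{\|T^*\|/2}$. Convexity of $|r|$ and the inequality $\sum_\beta|r-\Lambda_\beta|\ge N|r|-|j|$ give
$$\tfrac12\|T^*\|\ge\|V\bar W\|\ge N\|V\|-|j|\,|\vec Y|.$$
Since $|k|\le N$, we also have $|\det V|^k\le C^{|\vec Y|}|q|^{-N\|V\|}$. So each term of $Z(uq^\Lambda;q,q^{-1}|z)$ is bounded by $(C|z|)^{|\vec Y|}$. For small $|z|$, this series converges absolutely with a bound uniform in $\Lambda$.

It remains to bound the other factors of (2). Write $r_+=\max(r,0)$ and $Q=\sum\Lambda_\alpha^2$. Here $\gamma(x)=\prod_{i\ge1}(1-xq^i)^{-i}$. Use (14) for $i\le r$ and geometric decay for the other factors. Since $\sum_{i=1}^ri(r-i)=(r^3-r)/6$, we get
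$$|\gamma(q^{-r}u_\alpha/u_\beta)|\le C^{1+r^2}|q|^{r_+^3/6}.$$
The exponential in (2) has modulus at most
$$C^{1+Q}\,|z|^{Q/2}\,|q|^{k\sum\Lambda_\alpha^3/6}\exp\big(C|\log z|(1+\sqrt Q)\big).$$
Jensen's inequality, applied in either index, gives
$$\sum_{\alpha,\beta}(\Lambda_\alpha-\Lambda_\beta)_+^3\ge N\Big|\sum_\alpha(\Lambda_\alpha-j/N)^3\Big|\ge\Big|k\sum_\alpha\Lambda_\alpha^3\Big|-C(1+Q).$$
So the product of the cubic powers of $|q|$ is at most $C^{1+Q}$. The terms with a given $\Lambda$ therefore have total modulus at most
$$C\,(C|z|)^{Q/2}\exp\big(C|\log z|(1+\sqrt Q)\big).$$
This is summable over $\Lambda$ for small $|z|$, locally uniformly in $\log z$.

**The equation.** By absolute convergence, we may multiply the series and regroup their terms as in §2. So Theorem B(3) gives (4) as an identity of functions.

We have $Z(\rho u;q_1,q_2|z)=Z(u;q_1,q_2|\rho^kz)$ for a scalar $\rho$. Expanding the exponent in (2) and using $\sum\log u_\alpha=0$ gives
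$$\mathcal T_{j,0}(z)=z^{j^2/(2N)}\,q^{kj^3/(6N^2)-kj/12}\,\tau_j(q^{kj/N}z),\qquad \mathcal T_{j,m}(z)=\mathcal T_{j,0}(q^mz).$$
In particular, $\tau_j$ converges absolutely for small $|z|$.

Substitute these formulas into (4) with $m=0$. The first two terms have the same prefactor. The third has the extra factor $z^{1/N}q^{kj/N^2}=(q^{kj/N}z)^{1/N}$. Renaming $q^{kj/N}z$ as $z$ gives (3). ∎
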